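# The threshold for ω-regularity of separated nets in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a power of $\log\log$, how far a separated net of the plane can be from the integer lattice. Every such net admits a bijection onto $\mathbb Z^2$ which, together with its inverse, is homogeneous with modulus of continuity $t(\log\frac1t)^{3/4}(\log\log\frac1t)^{16}$. The exponent $3/4$ cannot be lowered. For the worst nets, the optimal bilipschitz constant on the ball of radius $R$ is $(\log R)^{3/4+o(1)}$. The same threshold governs the planar prescribed Jacobian equation with a measurable density bounded above and below.

**MSC classes:** 51F30, 52C23, 26B10, 26B35

## 1 Introduction

A *separated net* of $\mathbb R^d$ is a set whose mutual distances are bounded below and which meets every ball of some fixed radius. We ask how much distortion is needed to map such a set bijectively onto $\mathbb Z^d$. Distortion will be measured by the following notion of Dymond and Kaluža [7, 8], which extends one of McMullen [12].

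**Definition 1.1.** A *modulus of continuity* is a strictly increasing concave function $\omega$ on an interval $(0,a)$ with $\omega(0+)=0$. A mapping $f\colon X\subseteq\mathbb R^d\to\mathbb R^d$ is a *homogeneous $\omega$-mapping* if there are $C,c>0$ such that
$$|f(x)-f(y)|\le CR\,\omega\big(|x-y|/R\big)$$
for all $R>0$ and $x,y\in X\cap\overline B(0,R)$ with $0<|x-y|<cR$. A separated net $X$ is *$\omega$-regular* if there is a bijection $f\colon X\to\mathbb Z^d$ such that $f$ and $f^{-1}$ are homogeneous $\omega$-mappings. Otherwise it is *$\omega$-irregular*.

For $\omega(t)=t$ this is bilipschitz equivalence to the lattice. Answering a question of Furstenberg and Gromov, Burago and Kleiner [4] and McMullen [12] found nets for which it fails. McMullen also showed that each net is regular for some Hölder modulus.

Dymond and Kaluža [7] constructed irregular nets for $\omega(t)=t(\log\frac1t)^{\alpha_0}$, with some $\alpha_0(d)>0$. In [8] they proved that regularity for this modulus is strictly weaker than bilipschitz equivalence. Inoquio-Renteria and Viera [10] obtained regularity for logarithmic moduli under a decay assumption on the density fluctuations of the net. See [3, 18] for recent accounts.

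The problem of finding the threshold for the existence of $\omega$-irregular nets is put forward in [7] as the goal of this line of research. We locate the threshold in the plane.

### Growth of restricted Lipschitz constants.

There is also a more elementary way to measure distortion.

**Definition 1.2.** For a bijection $f$ between separated nets, let $\operatorname{bilip}_R(f)$ be the larger of the Lipschitz constants of the restrictions of $f$ and $f^{-1}$ to $\overline B(0,R)$.

If $f$ and $f^{-1}$ are homogeneous $\omega$-mappings, then
$$\operatorname{bilip}_R(f)\in O\big(R\,\omega(1/R)\big).\tag{1.1}$$
To see this, apply Definition 1.1 with a large multiple of $R$, and use that the nets are separated and $\omega(t)/t$ is decreasing. Thus lower bounds on $\operatorname{bilip}_R$ imply irregularity. Such bounds were anticipated in [7], but not obtained there.

### Structure of the Paper and Main Results

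For small $t$ put
$$\omega^-(t)=t\Big(\log\frac1t\Big)^{3/4}\Big(\log\log\frac1t\Big)^{-6},\qquad \omega^+(t)=t\Big(\log\frac1t\Big)^{3/4}\Big(\log\log\frac1t\Big)^{16}.$$

**Theorem 1.3.** *Every separated net of $\mathbb R^2$ is $\omega^+$-regular. In particular, it admits a bijection $f$ onto $\mathbb Z^2$ with $\operatorname{bilip}_R(f)\in O\big((\log R)^{3/4}(\log\log R)^{16}\big)$.*

**Theorem 1.4.** *There are $c>0$ and a separated net $X\subseteq\mathbb R^2$ such that every bijection $f\colon X\to\mathbb Z^2$ satisfies*
$$\operatorname{bilip}_R(f)\ge c\,(\log R)^{3/4}(\log\log R)^{-6}$$
*for all sufficiently large $R$. In particular, $X$ is $\omega$-irregular whenever $\omega\in o(\omega^-)$.*

So for $\omega(t)=t(\log\frac1t)^\beta$, irregular planar nets exist if $\beta<3/4$ and do not exist if $\beta>3/4$.

The continuous counterpart concerns the prescribed Jacobian equation in its weak form. Hölder solutions were found by Rivière and Ye [17] and McMullen [12], and obstructions by [4, 7, 12]. We write $\mathcal L$ for Lebesgue measure.

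**Theorem 1.5.**

(i) *For every measurable $\rho\colon\mathbb R^2\to(0,\infty)$ with $\rho$ and $1/\rho$ bounded, there is a homeomorphism $F$ of $\mathbb R^2$ such that $F_\sharp(\rho\mathcal L)=\mathcal L$ and $F$, $F^{-1}$ are homogeneous $\omega^+$-mappings.*

(ii) *There is a measurable $\rho\colon[0,1]^2\to[1,3]$ with the following property. If $\omega\in o(\omega^-)$, then the equation $F_\sharp(\rho\mathcal L)=\mathcal L|_{F([0,1]^2)}$ has no injective solution $F\colon[0,1]^2\to\mathbb R^2$ for which both $F$ and $F^{-1}$ have modulus of continuity $\omega$.*

Theorem 1.3 disproves two conjectures for $d=2$. In [7], irregular nets are predicted for every modulus smaller than all Hölder moduli. In [8] they are predicted inside the $\phi$-displacement class of $\mathbb Z^d$ whenever $R\omega(1/R)\in o(\phi(R))$. Both predictions fail for $\omega(t)=t\log\frac1t$. We leave open the correct power of $\log\log$, and the threshold for $d\ge3$.

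Section 2 collects tools. Section 3 proves Theorems 1.4 and 1.5(ii). Section 4 contains two perturbation lemmas, which are iterated in Section 5 to prove Theorems 1.5(i) and 1.3.

Here is an informal explanation of the exponent. Suppose that a mapping stretches the vertical direction by $L$, and that this stretch may grow only by a factor $1+\delta$ per scale. The level curves of its large component can then tilt by $\sqrt\delta$, but they must move together in bundles of $1/\delta$ curves. Since the curves of a bundle cannot be steered separately, they accumulate mass errors of order $\delta^{-1/2}\cdot\delta^{-1/2}$. The small component can absorb errors of order $\sqrt\delta L^2$. Hence $L^2\approx\delta^{-3/2}$, where $1/\delta$ is the number of scales.

## 2 Preliminaries and Notation.

**Conventions.** Vectors carry the Euclidean norm and matrices the Hilbert–Schmidt norm, both written $|\cdot|$. The positive constants $C,c$ may change from line to line. For a function $\psi$ on $\mathbb R^2$, put $\psi_t=t^{-2}\psi(\cdot/t)$. We fix a smooth even probability density $\eta$ supported in the unit disc. Lipschitz mappings are extended by Kirszbraun's theorem, with the same constant.

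**Jacobians and degree.** If $g,h$ are Lipschitz functions and one has compact support, then $\int\det D(g,h)=0$. Consequently, for Lipschitz mappings $F,G$ and a compactly supported Lipschitz function $U$,
$$\Big|\int U(\det DF-\det DG)\Big|\le C\sup_{\operatorname{supp}U}|F-G|\,\big(\operatorname{Lip}F+\operatorname{Lip}G\big)\int|\nabla U|.\tag{2.1}$$
We use standard properties of the Brouwer degree [9]. These include the product formula and the identity
$$\int_\Omega V(F)\det DF=\int V(y)\deg(F,\Omega,y)\,dy,\tag{2.2}$$
valid for a disc $\Omega$, a Lipschitz mapping $F$ and a continuous function $V$.

**Vector balancing.** Banaszczyk's theorem [2] says that finitely many vectors of norm at most $1/5$ can be given signs so that their sum lies in any prescribed closed convex set of standard Gaussian measure at least $1/2$. We need a consequence of it, obtained by the halving argument of Lovász, Spencer and Vesztergombi [11]. See [1] for related selection results.

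**Lemma 2.1.** *Let $V_1,\dots,V_N$ be subsets of the unit ball of a real Hilbert space, each having $0$ in its closed convex hull. Let $\ell_1,\dots,\ell_M$ be linear functionals of norm at most $1$. Then there are $v_i\in V_i$ with $\max_k|\ell_k(\sum_iv_i)|\le C\sqrt{\log 2M}$.*

*Proof.* Put $\|v\|_*=\max_k|\ell_k(v)|$. In any finite-dimensional subspace, the set $\{\|v\|_*\le C\sqrt{\log 2M}\}$ has Gaussian measure at least $1/2$. So every finite family of vectors of norm at most $2$ has a signed sum with $\|\cdot\|_*\le C\sqrt{\log2M}$.

For some large $q$, choose from each $V_i$ a list of $2^q$ elements, with repetitions, whose average has norm at most $1/N$. Split each list into pairs and sign all the differences simultaneously. Keep from each pair the element that receives a plus sign. This halves the lists and changes the sum of their averages by at most $C2^{-q}\sqrt{\log 2M}$ in $\|\cdot\|_*$. Repeat until each list has one element, and sum the errors. ∎

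## 3 Nets of large distortion.

We follow the scheme of [4, 12]: a pattern placed along a segment of almost maximal stretch forces a larger stretch at a smaller scale. The new ingredient is the pattern. It consists of columns of stripes with pairwise different frequencies. However a mapping shifts the columns against each other, their contributions stay almost orthogonal and cannot cancel.

In this section $m$ is a sufficiently large integer, constants are absolute, and
$$\lambda=\log m,\qquad\delta=\frac1{m\lambda^4},\qquad b=\sqrt m,\qquad \Pi=[0,mb]\times[0,m^3].$$
For $1\le k\le m$, put $\nu_k=1+k/m$. Define $\sigma(x)=2+\cos(\nu_kx_2)$ in the $k$th column $(k-1)b\le x_1<kb$ of $\Pi$.

**Lemma 3.1.** *Let $0<S\le m^{3/4}$, and let $F\colon\Pi\to\mathbb R^2$ be $S$-Lipschitz with $|F(0,m^3)-F(0,0)|\ge(1-\delta/2)Sm^3$. Then there is a $Cm$-Lipschitz function $U$, bounded by $Cm$ and vanishing outside $\Pi$, such that*
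$$\int U\sigma-\Big|\int U\det DF\Big|\ge1.$$

*Proof.* Write $F=S\cdot(\Psi,\Phi)$. After a rotation of the image, $\Phi(0,m^3)-\Phi(0,0)\ge(1-\delta/2)m^3$. Since $2mb\le\delta m^3/2$, the function $\kappa=1-\partial_2\Phi\ge0$ has mean at most $\delta$ on $\Pi$. The rows and columns of $D(\Psi,\Phi)$ have norm at most $1$, so almost everywhere
$$(\partial_1\Phi)^2\le2\kappa,\qquad(\partial_2\Psi)^2\le2\kappa.\tag{3.1}$$

Choose an interval $J\subseteq[0,m^3]$ of length $H\in[m\lambda^2,2m\lambda^2]$ such that $\kappa$ has mean at most $\delta$ on $Q=[0,mb]\times J$. By (3.1) there is $t_0\in J$ such that, for $w(x_1)=\Phi(x_1,t_0)-t_0$, the mean of $|w'|$ is at most $\sqrt{2\delta}$. Translating the image, we assume $w(0)=0$. Then $|w|\le m$.

Put $V(x_1)=\int_J\kappa(x_1,x_2)\,dx_2$. This is the variation of $\Phi(x_1,x_2)-x_2$ over $J$, so
$$|\Phi(x)-x_2-w(x_1)|\le V(x_1)\quad\text{on }Q.\tag{3.2}$$
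The function $V$ is nonnegative and $2$-Lipschitz, with mean at most $2\lambda^{-2}$. Hence $V\le C\sqrt{mb}\le m$, and $|\Phi-x_2|\le2m$ on $Q$.

Take a smooth $0\le\chi\le1$, supported in the middle half of $J$ and equal to $1$ on the middle quarter, with $|\chi'|,|\chi''|\le C/H$. Then $\chi(\Phi)$ vanishes on the top and bottom sides of $Q$. Define
$$Z(y)=\chi(y)\sum_{j=1}^m\frac{\sin\big(\nu_j(y-w(jb))\big)}{\nu_j},\qquad\zeta(x_1)=\frac{\min\{x_1,mb-x_1\}}{mb}.$$
Let $U=\zeta(x_1)Z'(\Phi)$ on $Q$, and $U=0$ elsewhere. It satisfies the required bounds.

For $p\in\{1,2\}$, $|\xi|\le4$ and $\xi+\xi'\ne0$, integration by parts gives
$$\Big|\int_J\chi(\Phi)^pe^{i\xi\Phi+i\xi'x_2}\,dx_2\Big|\le\frac{C(1+V(x_1))}{|\xi+\xi'|},\tag{3.3}$$
because $\chi(\Phi)^pe^{i\xi(\Phi-x_2)}$ has variation at most $C(1+V)$ in $x_2$.

Fix $x_1$ in the $k$th column and expand $\int_J\sigma Z'(\Phi)\,dx_2$ into exponentials. The terms containing $\chi'$ contribute $O(m)$. By (3.3), the other terms with nonzero frequency $\xi+\xi'$ contribute at most $C(1+V)m\lambda$ in absolute value. By (3.2), the remaining term is
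$$\frac12\int_J\chi(\Phi)\cos\big(\nu_k(\Phi-x_2-w(kb))\big)\,dx_2\ge\frac H8-H\big(V(x_1)+|w(x_1)-w(kb)|\big).$$
The mean of $|w(x_1)-w(kb)|$ over all columns is at most $b\sqrt{2\delta}\le2\lambda^{-2}$, and $\zeta$ has mean $1/4$. Therefore
$$\int U\sigma\ge\Big(\frac1{32}-\frac C\lambda\Big)\mathcal L(Q).\tag{3.4}$$

Next, (3.3) with $p=2$ gives $\int_JZ(\Phi)^2dx_2\le mH+C(1+V)m^2\lambda$. So $Z(\Phi)^2$ has mean at most $Cm$ on $Q$. Using $\int_Q\det D(\Psi,\zeta Z(\Phi))=0$, then (3.1) and the Cauchy–Schwarz inequality, we obtain
$$\Big|\int U\det DF\Big|=S^2\Big|\int_Q\zeta'Z(\Phi)\,\partial_2\Psi\Big|\le\frac{CS^2\sqrt{m\delta}}{mb}\mathcal L(Q)\le\frac C{\lambda^2}\mathcal L(Q).$$
Together with (3.4), this proves the lemma. ∎

**Proposition 3.2.** *Put $\varepsilon_m=\exp(-m\lambda^8)$. There is a measurable $\rho_m\colon\mathbb R^2\to[1,3]$ with the following property. For every $m^{3/4}$-Lipschitz $F\colon\mathbb R^2\to\mathbb R^2$ there is a $1$-Lipschitz function $U$, supported in $B(0,1)$, with*
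$$\int U\rho_m-\Big|\int U\det DF\Big|\ge\varepsilon_m.$$

*Proof.* Let $N=\lceil m\lambda^6\rceil$, $h_i=m^{-30i}$, $l_i=m^{-14}h_i$ and $t_i=m^4h_i$.

For each of $m^4$ equally spaced directions, take a family of parallel lines with spacing $h_i$. These are the lines of generation $i$. Cut them into segments of length $l_i$, and retain the segments at distance more than $3l_i$ from all other lines of that generation. Attach to each retained segment a similar copy of $\Pi$, with the segment in the role of $\{0\}\times[0,m^3]$. The rectangles of one generation have disjoint interiors. Moreover:

(a) Any segment of length $\ell\ge h_i$ on a line of generation $i$ is covered, up to a fraction $Cm^{-6}$, by retained segments contained in it. Indeed, at most $Cm^4\ell/h_i$ other lines come near it, and each spoils a length at most $Cm^4l_i$.

(b) The rectangles of generation $i$ cover at most a fraction $Cm^4l_i/h_i=Cm^{-10}$ of any disc of radius at least $h_i$.

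Start with the constant function $2$. For $i=1,\dots,N$ in turn, overwrite it on each rectangle of generation $i$ by the corresponding copy of $\sigma$. Call the result $\rho_m$. By (b), when any one of the rectangles is rescaled to $\Pi$, the function $\rho_m$ differs from $\sigma$ on a set of area at most $CNm^{-10}m^6\le Cm^{-2}$.

Now let $F$ be given. Put $\Omega_i=\overline B(0,1-2^{-i})$ and
$$S_i=\max\Big\{\frac{|F(x)-F(y)|}{|x-y|}:x,y\in\Omega_i,\ |x-y|\ge t_i\Big\}.$$
Let $F_i$ be an $S_i$-Lipschitz extension of $F|_{\Omega_i\cap t_i\mathbb Z^2}$. Then $|F-F_i|\le Cmt_i$ on $\Omega_i$. If $S_1\le1/2$, then $|\det DF_1|\le1/4$, and $U=(\frac12-|x|)_+$ works by (2.1).

Otherwise $1/2<S_1\le\dots\le S_{N+1}\le m^{3/4}$. So for some $i\le N$ and $S=S_{i+1}$,
$$S_i\ge m^{-1/N}S\ge(1-\delta/\lambda)S.$$
By subdivision, $F$ stretches some pair $x,y\in\Omega_i$ with $t_i\le|x-y|\le2t_i$ by the factor $S_i$. Replace $F$ by $F_{i+1}$, and then move $x,y$ by at most $Ch_i$ onto a common line of generation $i$. The stretch is still at least $(1-\delta/\lambda-Cm^{-4})S$. By (a), $F_{i+1}$ stretches the endpoints of a retained segment between them by at least $(1-\delta/2)S$. The attached rectangle lies in $\Omega_{i+1}$.

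Rescale domain and image by $1/u$, where $u=l_i/m^3$, and identify this rectangle with $\Pi$. Apply Lemma 3.1 to $F_{i+1}$. Replacing $\sigma$ by $\rho_m$ costs $O(1/m)$. In the new units $|F-F_{i+1}|\le Cm^{-8}$, so by (2.1) replacing $F_{i+1}$ by $F$ also costs $O(1/m)$. Returning to the original units and normalising $U$ to be $1$-Lipschitz leaves a gap of at least $cu^3/m\ge\varepsilon_m$. ∎

*Proof of Theorem 1.4.* Put $R_m=\varepsilon_m^{-2}$ and $z_m=(2R_m,0)$. For large $m$ the discs $B(z_m,R_m)$ are disjoint. Let $\rho(x)=\rho_m((x-z_m)/R_m)$ on these discs, and $\rho=1$ elsewhere. Cut each strip $\mathbb R\times[j,j+1]$, $j\in\mathbb Z$, by vertical segments into rectangles of $\rho$-mass $1$. Their centres form a separated net $X$.

Let $f\colon X\to\mathbb Z^2$ be a bijection. We claim that $\operatorname{bilip}_{R_m^2}(f)>m^{3/4}$ for all large $m$. Since $\log R_m^2=4m\log^8m$ and $\operatorname{bilip}_R$ increases with $R$, the claim and (1.1) give the theorem.

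Suppose that the claim fails for a large $m$, and write $L=m^{3/4}$, $R=R_m$, $z=z_m$. Let $F$ and $G$ be $L$-Lipschitz extensions of the restrictions of $f$ and $f^{-1}$ to $\overline B(0,R^2)$. Put
$$\Omega=B(z,3R),\qquad B'=B(0,R^2/2),\qquad Y=B'\cap G^{-1}(\overline B(z,R)).$$
As $m$ is large, $F(\overline\Omega)\subseteq B(0,R^2/4)$. Comparison with nearest net points gives
$$|G\circ F-\mathrm{id}|\le CL^2\ \text{ on }\overline\Omega,\qquad|F\circ G-\mathrm{id}|\le CL^2\ \text{ on }Y.$$

Thus $Y$ lies in the $CL^2$-neighbourhood of $F(\overline B(z,R))$. This neighbourhood is connected. It misses $F(\partial\Omega)$, because $G$ maps it into $B(z,2R)$. So $Y$ lies in a single component of $\mathbb R^2\setminus F(\partial\Omega)$. The product formula gives
$$1=\deg(G\circ F,\Omega,z)=\sum_\Delta\deg(F,\Omega,\Delta)\deg(G,\Delta,z),$$
where $\Delta$ runs over the bounded components. These lie in $B'$, so only the component containing $Y$ can contribute. Hence $\deg(F,\Omega,\cdot)$ is constantly $1$ or constantly $-1$ on $Y$.

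Let $U$ be $1$-Lipschitz and supported in $B(z,R)$. By (2.2),
$$\int U\det DF=\int_\Omega U(G\circ F)\det DF+O(L^4R^2)=\pm\int_{B'}U\circ G+O(L^4R^2).$$
The function $\mathbf 1_{B'}\,U\circ G$ is $L$-Lipschitz. It is nonzero on only $O(R^2)$ unit lattice squares, since $f^{-1}$ maps their vertices into $B(z,2R)$. Therefore
$$\int_{B'}U\circ G=\sum_{x\in X}U(x)+O(LR^2)=\int U\rho+O(LR^2).$$
So $\int U\rho-|\int U\det DF|\le CL^4R^2$ for every such $U$. After rescaling, Proposition 3.2 provides a $U$ for which this difference is at least $\varepsilon_mR^3=R^{5/2}$. This is a contradiction. ∎

*Proof of Theorem 1.5(ii).* For all large $m$, place a rescaled copy of $\rho_m|_{B(0,1)}$ on a disc of radius $m^{-3}$. Choose these discs disjoint, with their closed doubles in $(0,1)^2$, and put $\rho=1$ elsewhere.

Suppose that $F$ is a solution as in the statement. Rescale domain and image by $m^3$, and translate so that the $m$th disc becomes $B(0,1)$. Put $\Omega=B(0,2)$, $L=m^{3/4}$ and $\tau=\varepsilon_m^2$. Since $\omega\in o(\omega^-)$, for large $m$ both $F$ and $F^{-1}$ send pairs at distance $t\le4$ to pairs at distance at most $L\max\{t,\tau\}$.

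Let $\widetilde F$ be an $L$-Lipschitz extension of $F|_{\overline\Omega\cap\tau\mathbb Z^2}$. Then $|\widetilde F-F|\le CL\tau$ on $\overline\Omega$. The set $F(\overline B(0,1))$ has distance at least $1/L$ from $F(\partial\Omega)$. On this set, $\deg(\widetilde F,\Omega,\cdot)$ therefore equals $\deg(F,\Omega,\cdot)$, which is a constant $\pm1$.

Let $U$ be $1$-Lipschitz and supported in $B(0,1)$. Put $V=U\circ F^{-1}$ on $F(\Omega)$ and $V=0$ elsewhere. Then $|V\circ\widetilde F-U|\le CL^2\tau$ on $\Omega$, so (2.2) gives
$$\int U\det D\widetilde F=\pm\int V+O(L^4\tau)=\pm\int U\rho_m+O(L^4\tau).$$
This contradicts Proposition 3.2. ∎

## 4 Perturbing a strongly anisotropic diffeomorphism.

The solution in Theorem 1.5(i) will be built one scale at a time. We first describe the three ideas involved.

The first is to keep the derivative very anisotropic, with singular values about $L$ and $1/L$. Moving mass along the level curves of the large component then changes the derivative almost orthogonally to itself, so its norm changes only to second order. Orthogonal increments play a similar role in the constructions of Nash [14] and Uchiyama [19].

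The second is to shake the level curves so that the new detail of the density almost averages out along each of them. This recalls regularisation by noise [6]. Independent random shaking leaves too large an error, so we select the shaking with Lemma 2.1.

The third is a corrugation, again in the spirit of [14], which raises the anisotropy wherever it has become too small.

**Setting.** We work on the flat cylinder $\Sigma=\mathbb R\times(\mathbb R/2\pi\mathbb Z)$. Our mappings of $\Sigma$ are regarded as mappings of $\mathbb R^2$ commuting with translation by $(0,2\pi)$. By Hadamard's theorem, a smooth such $f$ is a diffeomorphism if $(Df)^{-1}$ exists and is bounded.

Fix $K\ge1$. In this section constants depend only on $K$, and $n$ is sufficiently large in terms of $K$. Put
$$\lambda=\log n,\quad\theta=\frac{\lambda^{-4}}{\sqrt n},\quad s=\frac\lambda{\sqrt n},\quad\mu=\frac{\lambda^2}{\sqrt n},\quad\Lambda=\lambda^{12},\quad L=\lambda^{16}n^{3/4}.$$
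These satisfy
$$\mu^2=\Lambda\theta^2,\qquad\lambda^2\Lambda^{3/2}\theta^{-2}=\theta L^2.\tag{4.1}$$

Define $\Gamma\colon\mathbb R^{12}\to\mathbb R^2$ by $\Gamma(\alpha)=\frac1{12}\sum_i(\cos\alpha_i,\sin\alpha_i)$. For $\alpha$ uniform in $[-\pi,\pi]^{12}$, the law of $\Gamma(\alpha)$ has Fourier transform $O(|\xi|^{-6})$. It therefore has an even $C^3$ density $\gamma$, supported in the closed unit disc. Call $\varrho$ *$r$-smooth* if it is the convolution of $\gamma_r$ with a function taking values in $[1/K,K]$. Then $|\nabla^i\varrho|\le Cr^{-i}$ for $i\le3$.

We shall use the submultiplicative norm
$$\|h\|_r=\sup|h|+\theta r\sup|\nabla h|.$$

**Definition 4.1.** Let $f$ be a smooth diffeomorphism of $\Sigma$, let $0<r\le n^{-200}$, and let $\varrho$ be $r$-smooth. Put $A=Df$ and $E=\det A/\varrho$. The triple $(f,\varrho,r)$ is *$n$-admissible* if:

- (A1) $1/2\le E\le2$ and $L/2\le|A|\le5L$.
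- (A2) $\theta r|\nabla A|\le\mu L$, $\ \theta r\big|\nabla\log|A|\big|\le\mu^2$ and $\theta r|\nabla\log E|\le\mu^2$.
- (A3) $|A(x)-A(x')|\le\mu L$ whenever $|x-x'|\le n^{100}r$.
- (A4) The field of directions most expanded by $A$ is orientable.

**Frames and patches.** Take an admissible triple, and rescale domain and image by a common factor so that $1\le r\le n$. Let $\bar A=A*\eta_{n^{50}}$. By (A3), $|\bar A-A|\le\mu L$. So the singular values of $\bar A$ are $\bar L=|A|+O(\mu L)$ and $O(\mu L)$.

By (A4) there are smooth, positively oriented orthonormal frames $(e_1,e_2)$ and $(v,u)$ with $\bar Ae_2=\bar Lu$ and $\bar Ae_1\in\mathbb Rv$. The first two derivatives of the frames and of $\log\bar L$ are $O(n^{-50})$.

Let $\{z_j\}$ be a maximal $n^{20}$-separated set and $B_j=B(z_j,2n^{20})$. Choose smooth $\chi_j$ supported in $B_j$, with $\sum\chi_j^2=1$ and with first two derivatives $O(n^{-20})$. Write $e_1^j,e_2^j,v^j,u^j,L_j$ for the values of the frames and of $\bar L$ at $z_j$. On $10B_j$ these frozen frames differ from the moving ones by $O(n^{-30})$.

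Let $(a_{ik})$ be the matrix of $A$, either in the moving frames or, on $10B_j$, in the frozen ones. Then
$$\|a_{12}\|_r+\|a_{21}\|_r+\|a_{22}-\bar L\|_r\le C\mu L,\qquad\|a_{11}\|_r+\theta r|\nabla a_{22}|\le C\mu^2L.\tag{4.2}$$
The first bound follows from (A2) and (A3). The bound on $a_{11}$ follows from $a_{11}a_{22}=\varrho E+a_{12}a_{21}$ and $\mu L\ge1$. The bound on $\nabla a_{22}$ follows by differentiating $|A|^2=\sum a_{ik}^2$.

On $10B_j$ define
$$\Psi_j(x)=(X_j,Y_j)=\Big((x-z_j)\cdot e_1^j,\ \frac{(f(x)-f(z_j))\cdot u^j}{L_j}\Big).$$
In the frozen frame, $|D\Psi_j-I|\le C\mu$. So $\Psi_j$ is a $(1+C\mu)$-bilipschitz embedding.

**Comparing triples.** Each of the next two lemmas produces a triple $(f',\varrho',r')$ and a diffeomorphism $T$ satisfying
$$|T-\mathrm{id}|\le r,\qquad|DT-I|\le Cs,\qquad|f'\circ T-f|\le Lr.\tag{4.3}$$
With $A'=Df'$ and $E'=\det A'/\varrho'$, we write
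$$\Delta_A=A'\circ T-A,\qquad\Delta_L=\log\frac{|A'\circ T|}{|A|},\qquad\Delta_E=\log\frac{E'\circ T}E.$$

**Lemma 4.2.** *Let $(f,\varrho,r)$ be $n$-admissible and $r'=r/\Lambda$. Suppose that $\varrho=\varrho'*\gamma_r$, where $\varrho'$ is $r'$-smooth. Then there are smooth diffeomorphisms $f',T$ satisfying (4.3) and*
$$\|\Delta_A\|_{r'}\le C\theta L,\qquad\|\Delta_L\|_{r'}\le C\theta\mu,\qquad\|\Delta_E\|_{r'}\le C\theta^2.$$

*Proof.* Choose units with $r'=1$ and $r=\Lambda$. In this proof $O(\epsilon)$ denotes a function with $\|\cdot\|_{r'}\le C\epsilon$. By (A2) and (4.1), $|D^2\Psi_j|\le C$.

*Step 1: a family of displacements.* For each $j$, tile the plane by closed rectangles with sides $w_1=\Lambda/\theta$ along $e_1^j$ and $w_2=\Lambda/\theta^2$ along $e_2^j$. Keep those that meet $B_j$, and say that they *belong to* $j$. The kept rectangles cover $\Sigma$.

Neighbouring frames almost agree, so each doubled rectangle $2R$ meets boundedly many others. Divide the rectangles into boundedly many classes, such that within a class the sets $2R$ are disjoint.

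Let $\beta_R$ be an affine copy of a fixed smooth cutoff, equal to $1$ near $R$ and supported in the interior of $2R$. For parameters $\alpha_R\in[-\pi,\pi]^{12}$, put
$$\alpha=\sum_R\beta_R\alpha_R,\qquad W=\Lambda\Gamma(\alpha),\qquad T=\mathrm{id}+W,\qquad g=(\varrho'\circ T)(1+\operatorname{div}W)-\varrho.$$
For every choice of the parameters, $|W|\le\Lambda$, $|D^2W|+|D^3W|\le C\theta^2$, and
$$DW=O(\theta),\qquad DWe_2=O(\theta^2),\qquad\det DT=1+\operatorname{div}W+O(\theta^3).\tag{4.4}$$
In particular, $g$ is bounded in $C^2$.

If the $\alpha_R$ are independent and uniform, then $\mathbb Eg(x)=0$ for every $x$. To see this, take $R\ni x$ and condition on all other parameters. Then $\alpha(x)$ is uniform modulo $2\pi$, while $\nabla\alpha(x)$ is fixed. So $\alpha(x)\bmod2\pi$ is independent of $\nabla\alpha(x)$, which has mean zero. Hence the term containing $\operatorname{div}W$ has mean zero. The other term has mean $\mathbb E\varrho'(Tx)=\varrho'*\gamma_r(x)=\varrho(x)$.

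*Step 2: balancing along level curves.* On $10B_j$ let $\varpi_j=EL_j/a_{22}$, using the frozen frames. By (A2), (4.1) and (4.2), $|\nabla\varpi_j|\le C\theta$. So $\varpi_j^*=\varpi_j*\eta_\theta$ is bounded in $C^2$ and equals $\varpi_j+O(\theta^2)$.

For a function $h$, put $\mathcal G_jh=(\chi_j^2\varpi_j^*h)\circ\Psi_j^{-1}$, extended by zero to the $(X,Y)$-plane. The linear operators $\mathcal G_j$ are uniformly bounded on $C^2$. We claim that the parameters can be chosen so that $G_j=\mathcal G_jg$ satisfies
$$\Big|\int_I\partial_Y^iG_j(X,Y)\,dX\Big|\le C\theta L^2\tag{4.5}$$
for $i\in\{0,1\}$, all $j$ and $Y$, and all intervals $I$ of length at most $n^3$.

We fix the parameters one class at a time. Let $g^{(c)}$ be the expectation of $g$ when the first $c$ classes are fixed. Then $g^{(0)}=0$. By disjointness within a class,
$$g^{(c)}-g^{(c-1)}=\sum_{R\text{ in class }c}g_R.$$
Here $g_R$ is supported in $2R$ and bounded in $C^2$. Among the parameters of class $c$ it depends only on $\alpha_R$, and its mean over $\alpha_R$ is zero.

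Consider the rectangles of class $c$ belonging to one index $j'$. Associate to each the vector
$$\xi_R=\Big(\int_I\mathcal G_jg_R(X,\cdot)\,dX\Big)_{j,I}\in\bigoplus_{j,I}H^2(\mathbb R).$$
Here $H^2$ is the Sobolev space, $j$ runs over the boundedly many indices with $B_j\cap2B_{j'}\ne\emptyset$, and $I$ runs over the dyadic intervals in $[-n^{21},n^{21}]$ with $1\le|I|\le n^3$.

The function $\mathcal G_jg_R$ is supported in a box of width $Cw_1$ and height $Cw_2$. Each dyadic level therefore contributes at most $Cw_1^2w_2$ to $\|\xi_R\|^2$. Hence $\|\xi_R\|\le Cw_1\sqrt{w_2\lambda}$.

Evaluation of a component, or of its derivative, at a point is a functional of bounded norm. Apply Lemma 2.1 to the ranges of the $\xi_R$ and to these evaluations at all $Y\in n^{-3}\mathbb Z$ with $|Y|\le n^{21}$. There are at most $n^C$ of them. We obtain parameters for which every such evaluation of $\sum\xi_R$ is at most $Cw_1\sqrt{w_2}\,\lambda$ in absolute value. Do this for all $j'$, and then pass to the next class.

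Only boundedly many pairs $(c,j')$ affect a given $G_j$. An interval of length at most $n^3$ is a union of $C\lambda$ dyadic intervals of length at least $1$ and two intervals of length at most $1$. Moving $Y$ to the grid changes the integral in (4.5) by at most $C$. So that integral is bounded by $Cw_1\sqrt{w_2}\,\lambda^2$, and (4.1) gives the claim.

*Step 3: moving mass along level curves.* Define
$$\mathcal Z_j(X,Y)=n^{-3}\int_0^{n^3}\!\!\int_0^\tau G_j(X-t,Y)\,dt\,d\tau.$$
Then $\partial_X\mathcal Z_j=G_j-n^{-3}\int_0^{n^3}G_j(X-t,Y)\,dt$. By (4.5),
$$|\mathcal Z_j|+|\nabla\mathcal Z_j|\le C\theta L^2,\qquad|\partial_X\mathcal Z_j-G_j|\le\theta^2.$$
Put $\mathcal Z_j^*=\mathcal Z_j*\eta_\theta$ and $Z_j=L_j^{-1}\mathcal Z_j^*\circ\Psi_j$. The function $Z_j$ is smooth and supported in $3B_j$. Since $\eta$ is even and $G_j$ is bounded in $C^2$,
$$\nabla Z_j=O(\theta L),\qquad(\partial_X\mathcal Z_j^*)\circ\Psi_j=\chi_j^2\varpi_jg+O(\theta^2).\tag{4.6}$$

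Define $f'$ by $f'\circ T=f+\sum_jZ_jv^j$. Then (4.3) holds, and
$$A'\circ T=(A+M)(DT)^{-1},\qquad M=\sum_jv^j\otimes\nabla Z_j=v\otimes\sum_j\nabla Z_j+O(n^{-20}).$$
Thus $M=O(\theta L)$ and $\det M=O(n^{-10})$.

In the frozen frames, the $j$th contribution to the mixed term of $\det(A+M)$ is
$$a_{22}\partial_1Z_j-a_{21}\partial_2Z_j=\frac{a_{22}}{L_j}(\partial_X\mathcal Z_j^*)\circ\Psi_j=\chi_j^2Eg+O(\theta^2).$$
The $Y$-derivative cancels here because $\nabla Y_j=(a_{21},a_{22})/L_j$. Summing over $j$ and using (4.4), we get
$$\det(A+M)=E(\varrho+g)+O(\theta^2)=E\,(\varrho'\circ T)\det DT+O(\theta^2).$$
Hence $\Delta_E=O(\theta^2)$, and $f'$ is a diffeomorphism.

Finally, $\Delta_A=M-A\,DW+O(\theta^2L)=O(\theta L)$. By (4.2), both $A^Tv$ and $Ae_1$ are $O(\mu L)$. With (4.4) this gives
$$\langle A,M\rangle=O(\theta\mu L^2),\qquad\langle A,A\,DW\rangle=\sum_iAe_i\cdot A\,DWe_i=O(\theta\mu L^2).$$
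So $|A'\circ T|^2=|A|^2+O(\theta\mu L^2)$, and $\Delta_L=O(\theta\mu)$. ∎

**Lemma 4.3.** *Let $(f,\varrho,r)$ be $n$-admissible, and suppose that (A3) holds with $n^{-1/2}$ in place of $\mu$. Put $\varrho'=\varrho$ and $r'=r$. Then there are smooth diffeomorphisms $f',T$ satisfying (4.3) and*
$$\|\Delta_A\|_r\le CsL,\qquad\|\Delta_L\|_r\le Cs\mu,\qquad\|\Delta_E\|_r\le Cs\theta.$$
*Moreover, $\Delta_L\ge s^2/5$ where $|A|\le\frac32L$, and $|\Delta_L|\le C\mu^3$ where $|A|\ge\frac72L$.*

*Proof.* Choose units with $\theta r=1$. Now $O(\cdot)$ refers to $\|\cdot\|_r$, and $\approx$ means equality up to $O(n^{-10})$. Choose bounded positive integers $c_j$ with $c_i\ne c_j$ whenever $i\ne j$ and $B_i\cap B_j\neq\emptyset$. Put
$$p=\sqrt2\sum_j\chi_j\cos(c_jX_j),\qquad P=\sqrt2\sum_j\chi_j\frac{\sin(c_jX_j)}{c_j},$$
$$P^*=\sum_{i,j,\pm}\chi_i\chi_j\frac{\sin(c_iX_i\pm c_jX_j)}{c_i\pm c_j}.$$
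The last sum is over ordered pairs of intersecting discs, omitting the terms with $i=j$ and a minus sign. Define $q,Q,Q^*$ by the same formulas with $Y_j$ in place of $X_j$. All six functions are $O(1)$.

Put $\zeta=A^Tu/\bar L=e_2+O(\mu)$. Since $\nabla X_j\approx e_1$, $\nabla Y_j\approx\zeta$ and $\sum\chi_j^2=1$,
$$\nabla P\approx pe_1,\quad\nabla P^*\approx(p^2-1)e_1,\quad\nabla Q\approx q\zeta,\quad\nabla Q^*\approx(q^2-1)\zeta.$$
Likewise $\nabla p\approx O(1)e_1$ and $\nabla q\approx O(1)\zeta$, with scalar factors.

Let $t=s\kappa(\bar L/L)$, where $\kappa$ is a fixed smooth cutoff equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Define
$$T=\mathrm{id}+tPe_2+\frac{t^2}4\big(P^*(q^2-1)e_1-(p^2-1)Q^*e_2\big),\qquad f'\circ T=f+t\bar LQv.$$
Write $b=(p^2-1)(q^2-1)$. In the moving frames,
$$DT=\begin{pmatrix}1+\frac14t^2b+O(\mu^3)&O(s^2)\\ tp+O(s^2)&1-\frac14t^2b+O(\mu^3)\end{pmatrix},\qquad D(f'\circ T)=\begin{pmatrix}1&tq\\0&1\end{pmatrix}A+O(n^{-9}).$$
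This gives (4.3) and $\Delta_A=O(sL)$. It also gives $\det DT=1+O(\mu^3)$ and $\det A'\circ T=\det A+O(\mu^3)$, so $f'$ is a diffeomorphism.

We have $T-\mathrm{id}=O(s)$ and $|\nabla^i\varrho|\le C\theta^i$. Hence $\varrho\circ T=\varrho+O(s\theta)$, and $\Delta_E=O(s\theta)$.

Put $\sigma=a_{12}/a_{22}$ and $\tau=a_{21}/a_{22}$. Both are $O(\mu)$. Multiplying the matrices and using (4.2), we find
$$A'\circ T=a_{22}\begin{pmatrix}O(\mu^2)&\sigma+tq+O(\mu^2)\\ \tau-tp+O(\mu^2)&1+\frac14t^2b+O(\mu^3)\end{pmatrix}.$$
On the other hand, $|A|^2=a_{22}^2(1+\sigma^2+\tau^2+O(\mu^4))$. Since $p^2+q^2+b/2=(p^2+1)(q^2+1)/2$, it follows that
$$\Delta_L=\tfrac14t^2(p^2+1)(q^2+1)+t(\sigma q-\tau p)+O(\mu^3).$$
So $\Delta_L=O(s\mu)$. Where $|A|\ge\frac72L$ we have $t=0$, and where $|A|\le\frac32L$ we have $t=s$. The stronger form of (A3) gives $|\sigma|+|\tau|\le Cn^{-1/2}=Cs/\lambda$. The last two assertions follow. ∎

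## 5 Regularity of all planar nets.

We now iterate Lemmas 4.2 and 4.3. The limit mapping leaves a small error in the density, which a bilipschitz mapping removes. The exponential map then carries the solution from the cylinder to the plane.

Extend $\omega^+$ from a neighbourhood of $0$ to a concave, strictly increasing function on $(0,\infty)$ that is eventually affine.

Call a measure $\nu$ on $\Sigma$ *nearly uniform* if the following holds for all small $t>0$ and all $y\in\Sigma$. There is a number $c(t,y)$, uniformly comparable to $e^{2y_1}$, such that
$$\Big|\nu*\psi_t(y)-c(t,y)\int\psi\Big|\le C_\psi\,\varepsilon(t)\,e^{2y_1}\tag{5.1}$$
for every smooth $\psi$ supported in the unit disc. Here $\varepsilon$ is a fixed function with $\varepsilon(0+)=0$ and $\int_0\varepsilon(t)\,dt/t<\infty$.

**Proposition 5.1.** *Let $\sigma\colon\Sigma\to(0,\infty)$ be measurable, with $\sigma$ and $1/\sigma$ bounded. There is a homeomorphism $f$ of $\Sigma$ such that $f$ and $f^{-1}$ have modulus of continuity $C\omega^+$, the first coordinate of $f-\mathrm{id}$ is bounded, and $f_\sharp(\sigma e^{2x_1}\mathcal L)$ is nearly uniform.*

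*Proof.* Put $K=\sup\sigma/\inf\sigma$, and choose $n_0$ large in terms of $K$. The construction runs in rounds $n=n_0,n_0+1,\dots$. Round $n$ uses the parameters of Section 4 for that $n$; we write $L_n$ for $L$ when needed. It consists of $\lceil\log n\rceil$ applications of Lemma 4.2, followed by one application of Lemma 4.3.

Starting from $r_0=n_0^{-200}$, this determines all scales $r_0>r_1>\cdots$ in advance. The scale $r^{(n)}$ at the start of round $n$ satisfies
$$r^{(n+1)}=\Lambda^{-\lceil\log n\rceil}r^{(n)}\le n^{-1000}r^{(n)}.\tag{5.2}$$

*Step 1: the initial triple.* Take a uniformly Lipschitz partition of unity $(\varphi_i)$ with bounded overlap and supports of diameter at most $\tau$. Put
$$c_i=\frac{\int\sigma\varphi_i}{\int\varphi_i},\qquad\varrho=\sigma\sum_i\frac{\varphi_i}{c_i}.$$
Then $1/K\le\varrho\le K$. Also $\sigma e^{2x_1}=\varrho h$, where $h$ is comparable to $e^{2x_1}$ and $\log h$ is Lipschitz.

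Let $\varrho_k=\varrho*\gamma_{r_k}*\gamma_{r_{k+1}}*\cdots$. The kernel is supported in $\overline B(0,2r_k)$. Moreover, $\varrho_k$ is $r_k$-smooth and $\varrho_k=\varrho_{k+1}*\gamma_{r_k}$, as Lemma 4.2 requires.

Each term of $\varrho-1=\sum\varphi_i(\sigma/c_i-1)$ has integral zero, so $\|\varrho_0-1\|_{r_0}\le C\tau/r_0$. Choose $\tau$ so that this is at most $n_0^{-2}$. Then the shear $(x_1,x_2)\mapsto(x_1,x_2+2L_{n_0}x_1)$ forms an $n_0$-admissible triple with $\varrho_0$ and $r_0$.

*Step 2: the induction.* We show that the hypotheses of the lemmas hold at every step, and that $L_n\le|A|\le4L_n$ at the start of round $n$. Points are followed along the mappings $T$. By (4.3), their composition over at most three consecutive rounds is $2$-bilipschitz.

During round $n$, the total change of $\log E$ is at most
$$C(\lambda\theta^2+s\theta)\le\frac C{n\log^3n}.\tag{5.3}$$
This is summable, so $E$ stays in $[1/2,2]$.

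The applications of Lemma 4.2 in round $n$ change $\log|A|$ by at most $C\lambda\theta\mu=C/(n\lambda)$ in total. Lemma 4.3 then changes it by $o(1)$. That change is at least $\lambda^2/(5n)$ where $|A|\le\frac32L_n$, and it is $o(1/n)$ where $|A|\ge\frac72L_n$. Since $\log(L_{n+1}/L_n)=(\frac34+o(1))/n$, the round ends with $L_{n+1}\le|A|\le4L_{n+1}$. This proves (A1).

After Lemma 4.2, the three left-hand sides in (A2) are at most $C\theta L$, $C\theta\mu$ and $C\theta^2$, because the old bounds are divided by $\Lambda$. After the subsequent use of Lemma 4.3 they are at most $CsL$, $Cs\mu$ and $Cs\theta$. So (A2) persists, also with the parameters of the next round.

For (A3), follow two points at distance at most $n^{100}r$ back to the start of round $n-1$. By (A2) and (5.2), the values of $A$ at the resulting points differ by at most $n^{-10}$. If $n=n_0$, go back to the shear instead, whose derivative is constant. The intervening changes of $A$ total at most $C(\lambda\theta+s)L\le\mu L/2$. This proves (A3).

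Just before Lemma 4.3 the scale is already $r^{(n+1)}$, so it suffices to go back to the start of round $n$. The changes then total at most $C\lambda\theta L\le n^{-1/2}L/2$. This gives the stronger form of (A3). Finally, (A4) persists because $|\Delta_A|=o(L)$ at each step.

*Step 3: the limit.* From now on constants may depend on all the choices made. Let $f_n,\varrho^{(n)},E_n$ be the data at the start of round $n$. The mappings $f_n^{\pm1}$ are $CL_n$-Lipschitz. By (4.3), a step at scale $r$ changes the mapping by at most $CLr$, and hence its inverse by at most $CL^2r$. So $f_n$ converges to a homeomorphism $f$, and for large $n$
$$|f-f_n|+|f^{-1}-f_n^{-1}|\le n^2r^{(n)}.\tag{5.4}$$
The first coordinate of $f-\mathrm{id}$ is bounded, since $f$ is at bounded distance from the shear.

Given a small $t$, choose $n$ with $r^{(n-1)}\le t<r^{(n-2)}$. Then $n\le C\log\frac1t$ and $r^{(n)}\le n^{-900}t$. By (5.4), $f^{\pm1}$ send pairs at distance $t$ to pairs at distance at most $CL_nt\le C\omega^+(t)$.

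For $\nu=f_\sharp(\varrho h\mathcal L)$ we have
$$\nu*\psi_t(y)=\int\psi_t(y-f(x))\,h(x)\varrho(x)\,dx.$$
The integrand is supported within distance $CL_nt$ of $f_n^{-1}(y)$. Replace $f$ by $f_n$, using (5.4). Then replace $\varrho$ by its mollification $\varrho^{(n)}$, moving the mollifier onto the other factors. The total error is at most $C_\psi n^{10}(r^{(n)}/t)e^{2y_1}$, which is negligible. After a change of variables, the resulting integral is
$$\int\psi_t(y-y')\,\frac h{E_n}\big(f_n^{-1}(y')\big)\,dy'.$$

On a disc of radius $CL_nt$, the oscillation of $\log(h/E_n)$ is at most $C/(n\log^3n)$. For $h$ this is clear. For $E_n$, go back to the start of round $n-3$ and use (A2), (5.2) and (5.3). Hence (5.1) holds with $c(t,y)=(h/E_n)(f_n^{-1}(y))$ and $\varepsilon(t)=1/(n\log^3n)$. Finally, by (5.2),
$$\int_0\varepsilon(t)\frac{dt}t\le C\sum_n\frac{\log n\,\log\log n}{n\log^3n}<\infty.\qquad∎$$

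The next lemma is a variant of the summability criteria of Rivière and Ye [17] and of Burago and Kleiner [5]; see also Navas [15]. We prove it by Moser's flow method [13].

**Lemma 5.2.** *If $\nu$ is nearly uniform, then there is a bilipschitz homeomorphism $H$ of $\Sigma$ such that $H-\mathrm{id}$ is bounded and $H_\sharp\nu=e^{2y_1}\mathcal L$.*

*Proof.* For $0<t\le t_0$, with $t_0$ small, the density $m^t=\nu*\eta_t$ is uniformly comparable to $e^{2y_1}$. Put $\psi(z)=z\eta(z)$ and $V^t=(\nu*\psi_t)/m^t$. Since $\partial_t\eta_t=-\operatorname{div}\psi_t$, we have
$$\partial_tm^t+\operatorname{div}(m^tV^t)=0.$$
The functions $\psi$, $D\psi$ and $\nabla\eta$ have integral zero. So (5.1) gives $|V^t|\le C\varepsilon(t)$ and $|DV^t|\le C\varepsilon(t)/t$.

The flow from time $t$ to time $t_0$ pushes $m^t\mathcal L$ to $m^{t_0}\mathcal L$. By Grönwall's inequality these flows are uniformly bilipschitz. As $t\to0$ they converge uniformly to a bilipschitz homeomorphism of bounded displacement, which pushes $\nu$ to $m^{t_0}\mathcal L$.

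Compose it with
$$y\mapsto\Big(\frac12\log\Big(2\int_{-\infty}^{y_1}m^{t_0}(\xi,y_2)\,d\xi\Big),\ y_2\Big),$$
which pushes $m^{t_0}\mathcal L$ to $e^{2y_1}\mathcal L$. This mapping is bilipschitz and of bounded displacement, because $m^{t_0}$ is comparable to $e^{2y_1}$ and $|\nabla m^{t_0}|\le Ce^{2y_1}$. ∎

*Proof of Theorem 1.5(i).* Identify $\Sigma$ with $\mathbb C/2\pi i\mathbb Z$. Apply Proposition 5.1 to $\sigma(x)=\rho(e^x)$, then Lemma 5.2, and put $\Theta=H\circ f$. Define $F(e^x)=e^{\Theta(x)}$ and $F(0)=0$.

Then $|F(z)|$ is comparable to $|z|$, so $F$ is a homeomorphism of the plane. The exponential map has Jacobian $e^{2x_1}$, so $F_\sharp(\rho\mathcal L)=\mathcal L$. For distinct $z,z'$ with $|z'|\le|z|\le R$,
$$|F(z)-F(z')|\le C|z|\,\omega^+\Big(\frac{|z-z'|}{|z|}\Big)\le CR\,\omega^+\Big(\frac{|z-z'|}R\Big).$$
The first inequality follows from the modulus of $\Theta$ if $|z-z'|\le|z|/2$, and from $|F(z)|+|F(z')|\le C|z|$ otherwise. The second follows from concavity. The same argument applies to $F^{-1}$. ∎

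*Proof of Theorem 1.3.* We use the matching argument of [4, 12]. Let $V_x$, $x\in X$, be the Voronoi cells of a separated net $X$. Put $\rho=1/\mathcal L(V_x)$ on $V_x$, and let $F$ be the homeomorphism just constructed.

The sets $F(V_x)$ form a locally finite tiling by compact sets of area $1$, as do the unit lattice squares. The intersection graph of the two tilings is locally finite and satisfies Hall's condition on both sides. By the marriage theorem [16], there is a bijection $g\colon X\to\mathbb Z^2$, together with points $\hat x\in V_x$ satisfying $|F(\hat x)-g(x)|\le2$.

Let $x,y\in X\cap\overline B(0,R)$ be distinct. Then $R$ and $|x-y|$ are bounded below, so $|\hat x|,|\hat y|\le CR$ and $|\hat x-\hat y|\le C|x-y|$. Therefore
$$|g(x)-g(y)|\le4+CR\,\omega^+\big(|x-y|/R\big).$$
The constant $4$ can be absorbed, because $R\,\omega^+(|x-y|/R)\ge c|x-y|\ge c$. So $g$ is a homogeneous $\omega^+$-mapping. Exchanging the two nets and using $F^{-1}$ gives the same for $g^{-1}$. The bound on $\operatorname{bilip}_R$ follows from (1.1). ∎
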